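\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}

\title{Algebraic numbers, periods and intervals of Hilbert-Kunz multiplicities (in every characteristic)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be any prime and $F=\Z/p$. For $p=2$, Monsky showed that the Hilbert-Kunz multiplicity of $g+x^3+y^3+xyz$ is algebraic whenever $g$ is strongly rational. He assumed a conjecture that Truong has since proved. One of these multiplicities is a quadratic irrational, and Monsky believed another to have degree $8$. We show that for every $p$ and \emph{every} real algebraic number $\xi$, the number $\xi+N$ is the Hilbert-Kunz multiplicity of a polynomial over $F$ for all large integers $N$. The same holds when $\xi$ is any real period, such as $\pi$ (Theorem \ref{main3}). For power series more is true. Every sufficiently large real number is the multiplicity of a power series in $8$ variables over $F$ (Theorem \ref{main1}), and every real number $\ge\min(p,4)$ is the multiplicity of a complete intersection over $F$ (Theorem \ref{main2}). We do not decide whether all the numbers between $1$ and $\min(p,4)$ occur.
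\end{abstract}

\section{Adding a Fermat form of degree $p+1$}
\label{s1}

In this section we show how to turn the whole Hilbert-Kunz function of one power series, lower order terms included, into the Hilbert-Kunz multiplicity of another. Throughout the paper $F=\Z/p$ and $q=p^n$. Dimensions of vector spaces of characteristic $p$ are taken over $F$.

\begin{definition}
Let $f\ne0$ lie in the maximal ideal of $F[[u_1,\dots,u_r]]$. Then $V_n(f)$ is $F[[u_1,\dots,u_r]]/(u_1^q,\dots,u_r^q)$, made into an $F[T]$-module by letting $T$ act as $f$. We put
\[
\phi_f(i/q)=q^{-r}\dim V_n(f)/T^iV_n(f),\qquad e_n(f)=q^r\phi_f(1/q),\qquad \mu(f)=\lim q^{1-r}e_n(f).
\]
The Hilbert-Kunz multiplicity of a local ring $R$ is written $\mu(R)$.
\end{definition}

Flatness of Frobenius shows that $\phi_f(i/q)$ depends only on the fraction $i/q$. Weierstrass preparation, over an extension field, gives $e_n(f)\le(\ord f)q^{r-1}$. We use the following result of \cite{M83} without comment. Let $R$ be a $d$-dimensional Noetherian local ring of characteristic $p$, let $I$ be primary to its maximal ideal, and let $M$ be a finitely generated module. Then $q^{-d}\,\mathrm{length}(M/I^{[q]}M)$ converges, and the limit is additive in $M$ and vanishes when $\dim M<d$. In particular $\mu(f_1f_2)=\mu(f_1)+\mu(f_2)$.

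Let $\Gamma$ be the ring of Han and Monsky \cite{HM}. It has as $\Z$-basis the classes $\delta_a$ of the modules $F[T]/T^a$, $a\ge1$, and we set $\delta_0=0$. The product is $\otimes_F$, with $T$ acting as $T\otimes1+1\otimes T$. We write a module and its class in the same way. Let $\ell:\Gamma\to\Z$ be the additive map with $\ell(\delta_a)=1$ for $a\ge 1$. Then $e_n(f)=\ell(V_n(f))$, and $V_n(f_1+f_2)=V_n(f_1)V_n(f_2)$ when $f_1$ and $f_2$ have no variable in common. In this section, the summands of such a sum are always in disjoint sets of variables. The following facts are standard.

\begin{lemma}
\label{gamma}
Suppose $0\le a,b\le q$, and let $*$ be the additive map $\delta_a\mapsto\delta_{q-a}$, taken modulo $\Z\delta_q$.
\begin{enumerate}
\item[(1)] $\ell(\delta_aV)=\dim V/T^aV$.
\item[(2)] $\delta_a\delta_q=a\delta_q$.
\item[(3)] If $0\to V\to V'\to V''\to0$ is exact and $V'$ is free over $F[T]/T^q$, then $V''\equiv V^*$ modulo $\Z\delta_q$.
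\item[(4)] $\delta_{q-a}\delta_{q-b}=\delta_a\delta_b+(q-a-b)\delta_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cokernel of $x+T$ on $V[x]/x^a$ is $V/T^aV$, which is (1). The module $\delta_a\delta_q$ is killed by $T^q$, has dimension $aq$, and has $a$ blocks, which gives (2). For (3), apply Schanuel's lemma, using the sequences $0\to\delta_{q-a}\to\delta_q\to\delta_a\to0$. Tensoring such a sequence with $\delta_b$ shows that $\delta_{q-a}\delta_b\equiv(\delta_a\delta_b)^*$. Use this twice and compare dimensions to get (4).
\end{proof}

For the rest of the paper $g=x^{p+1}+y^{p+1}$, and $G_k$ is the sum of $k$ copies of $g$. The next lemma can be extracted from the theory of diagonal hypersurfaces in \cite{HM}, but a direct proof is shorter.

\begin{lemma}
\label{fermat}
$V_{n+1}(g)=V_n(g)+(p^2-1)q\,\delta_q$.
\end{lemma}

\begin{proof}
For an ideal $I$ of $F[[x,y]]$ containing $g$, write $[I]$ for $F[[x,y]]/I^{[q]}$ with $T$ acting as $g$. Multiplication by $x^{pq}$ and by $y^{pq}$ gives exact sequences
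\[
0\to[x,y]\to[x^{p+1},y]\to[x^p,y]\to0,\qquad 0\to[x^p,y]\to[x^p,y^{p+1}]\to[x^p,y^p]\to0 .
\]
The middle ideals are generated by the regular sequences $g,y$ and $x^p,g$. So the middle modules are free over $F[T]/T^q$. Lemma \ref{gamma}(3) gives $[x^p,y^p]\equiv[x,y]$, and we compare dimensions.
\end{proof}

\begin{theorem}
\label{amp}
$\displaystyle\mu(G_k+f)=(p^{2k}-1)\sum_{j\ge1}p^{(1-2k)j}\,\phi_f(p^{-j})$. In particular $\displaystyle\mu(G_k+f)\le\frac{p^{2k}-1}{p^{2k-1}-1}$.
\end{theorem}

\begin{proof}
By Lemma \ref{fermat} each block of $V_n(g)$ has size $p^i$ with $i<n$ (we take $n\ge1$), and the blocks of size $\le p^i$ have total dimension $p^{2(i+1)}$. By Lemma \ref{gamma}(2) the same holds for $V_n(g)^k$, with total dimension $p^{2k(i+1)}$. Therefore
\[
V_n(G_k)=\delta_1+(p^{2k}-1)\sum_{0\le i<n}p^{(2k-1)i}\delta_{p^i}.
\]
If $f$ has $r$ variables, Lemma \ref{gamma}(1) now gives
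\[
e_n(G_k+f)=e_n(f)+(p^{2k}-1)\sum_{0\le i<n}p^{(2k-1)i}q^r\phi_f(p^{i-n}).
\]
Divide by $q^{2k+r-1}$ and put $j=n-i$. The inequality follows from $\phi_f\le1$.
\end{proof}

\begin{remark}
The idea of reading the multiplicity of a sum as a special value of a generating series comes from \cite{M09b}, where it is carried out for $p=2$ with $uv$ in place of $G_k$.
\end{remark}

The bound in Theorem \ref{amp} tends to $p$ as $k$ grows. For large $p$ a complete intersection does better.

\begin{theorem}
\label{ci}
Let $R_f$ be the quotient of $F[[X,Y,Z,X',Y',Z',u_1,\dots,u_r]]$ by $XY-Z^{p+1}$, $X'Y'-Z'^{\,p+1}$ and $X+Y+X'+Y'+f$. Then
\[
\mu(R_f)=\frac{4p(p+1)+\mu(G_2+f)}{(p+1)^2}<4 .
\]
\end{theorem}

\begin{proof}
Put $X=x^{p+1}$, $Y=y^{p+1}$, $Z=xy$, and likewise with primes. The first two equations define a normal domain, over which $S=F[[x,y,x',y',u_1,\dots,u_r]]$ is finite of rank $(p+1)^2$. So $S$ is free of this rank at each height one prime, and $S/(G_2+f)$ is an $R_f$-module of rank $(p+1)^2$. With $W=[x^{p+1},y^{p+1},xy]$, it follows that
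\[
(p+1)^2\mu(R_f)=\lim q^{-r-3}\,\ell(W^2\,V_n(f)).
\]
Multiplication by $(xy)^q$ gives an exact sequence $0\to[x^p,y^p]\to[g,y^{p+1}]\to W\to0$. So $\dim W=(2p+1)q^2$, and $W\equiv V_n(g)^*$ by Lemmas \ref{gamma}(3) and \ref{fermat}. Lemma \ref{gamma}(4) and a count of dimensions give $W^2=V_n(G_2)+4p(p+1)q^3\delta_q$. This proves the formula, and the inequality follows from Theorem \ref{amp}.
\end{proof}

\begin{lemma}
\label{near1}
There are quadratic forms over $F$ whose multiplicity is greater than $1$ and arbitrarily close to $1$.
\end{lemma}

\begin{proof}
Counting monomials gives $V_n(uv)=\delta_q+2\sum_{a<q}\delta_a$. By Lemma \ref{gamma}(4), $\delta_a\delta_b$ contains at least $a+b-q$ copies of $\delta_q$. So $V_n(uv+u'v')$ contains at least $(\frac23+o(1))q^3$ copies. Now $\ell(\delta_qV_n(f))=q^r$, while $\ell(\delta_aV_n(f))\le a\,e_n(f)$ for every $a$. Hence $\mu(uv+u'v'+f)\le\frac23+\frac13\mu(f)$. Iterating, we find that $\mu(\sum_{i=1}^{2j+1} u_iv_i)\to1$. These multiplicities exceed $1$, because an unmixed complete local ring with $\mu=1$ is regular \cite{WY}.
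\end{proof}

\section{A Hilbert-Kunz function that depends on a $p$-adic integer}
\label{s2}

We now write down power series $f_\alpha$ whose Hilbert-Kunz functions record the digits of a $p$-adic integer $\alpha$. Let $v$ be the $p$-adic valuation. Put $O=F[[w]]$ and $\tau=1+w$. For $\alpha=\sum\alpha_ip^i$ in $\Z_p$ we have the element $\tau^\alpha=\prod(1+w^{p^i})^{\alpha_i}$ of $O$, and $\ord(\tau^\alpha-\tau^\beta)=p^{v(\alpha-\beta)}$.

\begin{definition}
\label{falpha}
$\alpha$ is \emph{admissible} if $\alpha_0=1$, $\alpha_1=\alpha_2=0$, $\alpha_i=1$ for odd $i\ge3$, and $\alpha_i\in\{0,1\}$ for even $i\ge4$. These last digits are called \emph{free}. For admissible $\alpha$ put $c=(\tau^\alpha-\tau)/(\tau^\alpha-1)$ and
\[
f_\alpha=w\,(M-N)(M-\tau N)(M-cN),\qquad\text{where } M=x_1x_2x_3,\quad N=y_1y_2 .
\]
\end{definition}

Thus $c$ lies in $O$ and has order $p^3-1$, and $f_\alpha$ is a power series of order $8$ in $6$ variables. Let $B=O[z]/\big((z-1)(z-\tau)(z-c)\big)$, which has $O$-basis $1,z,z^2$.

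\begin{lemma}
\label{ha}
For $a\ge2$ let $h_a$ be the coefficient of $z^2$ in the element $z^a$ of $B$. Then $1+\ord h_a=p^{v(\alpha-a)}$.
\end{lemma}

\begin{proof}
Note that $\tau-c=(1-c)\tau^\alpha$. Lagrange interpolation at $1,\tau,c$ gives
\[
-w(1-c)(\tau-c)\,h_a=(\tau-c)-(1-c)\tau^a-wc^a=(1-c)(\tau^\alpha-\tau^a)-wc^a .
\]
Put $j=v(\alpha-a)$. The two terms on the right have orders $p^j$ and $1+a(p^3-1)$, and it suffices to show that the second is larger. If $j\le3$ this follows from $a\ge2$. If $j\ge4$, one of $\alpha_{j-1}$ and $\alpha_{j-2}$ is $1$. Then $a\ge p^{j-2}$, and we use $p^3-1\ge p^2$.
\end{proof}

\begin{lemma}
\label{smith}
Regard $M$ and $N$ as indeterminates, and let $\Theta=(M-N)(M-\tau N)(M-cN)$. For $a,b\ge1$, the isomorphism class of the $O$-module $O[M,N]/(M^a,N^b,\Theta)$ is independent of $\alpha$, unless $a=b+1$. In that case the module is the direct sum of $O/(h_a)$ and a module independent of $\alpha$.
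\end{lemma}

\begin{proof}
We examine the part of degree $d$, which is plainly independent of $\alpha$ when $d\le1$. Let $P_i\subset B$ be the span of $1,\dots,z^i$. So $P_i=0$ for $i<0$ and $P_i=B$ for $i\ge2$. When $d\ge2$, setting $M=z$ and $N=1$ identifies our part with $B/(z^aP_{d-a}+P_{d-b})$. Since $B/wB=F[z]/(z(z-1)^2)$, the elements $1,z^a,z^{a+1}$ form an $O$-basis of $B$. The following list covers all cases.
\begin{enumerate}
\item[(1)] If $d-b\ge2$, or if $d-b\ge0$ and $d-a\ge1$, the part is $0$.
\item[(2)] If $d-b\le0$ and $d-a\le1$, we are dividing by a subset of the basis $1,z^a,z^{a+1}$. The part is free, of rank independent of $\alpha$.
\item[(3)] If $d-b<0$ and $d-a\ge2$, the part is $B/z^aB\cong O/(c^a)=O/(w^{a(p^3-1)})$.
\item[(4)] If $d-b=1$ and $d<a$, the part is free of rank $1$.
\item[(5)] If $d-b=1$ and $d=a$, the part is $O/(h_a)$.\qedhere
\end{enumerate}
\end{proof}

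\begin{theorem}
\label{hk}
There are constants $C_n$ such that for every admissible $\alpha$ and every $n\ge1$,
\[
e_n(f_\alpha)=C_n-12(p-1)p^{n-1}\sum_{i<n}(n-i)\,\alpha_ip^i .
\]
\end{theorem}

\begin{proof}
Write $\sim$ for equality up to a term independent of $\alpha$. A block of $V_n(x_1x_2x_3)$ is generated by a monomial whose least exponent is $0$. If the greatest exponent is $j$ the block has size $q-j$, and for $j\ge1$ there are $6j$ such monomials. So
\[
V_n(M)=\delta_q+\sum_{a<q}6(q-a)\delta_a,\qquad V_n(N)=\delta_q+2\sum_{b<q}\delta_b .
\]
Each pair of blocks $\delta_a,\delta_b$ contributes to $e_n(f_\alpha)$ the length of the cokernel of $w\Theta$ on $(O/w^q)[M,N]/(M^a,N^b)$. Put the endomorphism $\Theta$ of the free $O$-module $O[M,N]/(M^a,N^b)$ in Smith normal form. A diagonal entry of order $d$ contributes $\min(q,d+1)$. By Lemmas \ref{ha} and \ref{smith},
\[
e_n(f_\alpha)\sim12\sum_{a=0}^{q-1}(q-a)\min\big(q,p^{v(\alpha-a)}\big).
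\]
Here we have added the terms $a=0,1$ and dropped the term $a=q$. This is harmless, since $v(\alpha-a)$ is independent of $\alpha$ for these $a$.

Now $\min(q,p^{v(\alpha-a)})$ is $1$ plus the sum of $p^j-p^{j-1}$ over those $j$ in $[1,n]$ with $a\equiv\alpha$ modulo $p^j$. Put $A_j=\sum_{i<j}\alpha_ip^i$. The $a$ in $[0,q)$ congruent to $\alpha$ modulo $p^j$ are the $A_j+lp^j$ with $0\le l<q/p^j$. The sum of $q-a$ over them is $\sim-A_jq/p^j$. So $e_n(f_\alpha)\sim-12(p-1)p^{n-1}\sum_{j=1}^nA_j$, as asserted.
\end{proof}

\section{Intervals of multiplicities}
\label{s3}

Brenner \cite{Br} was the first to prove that a Hilbert-Kunz multiplicity can be irrational. Truong \cite{Tr} proved the conjecture assumed in \cite{M09a} and \cite{M09b}, and found a hypersurface over $\Z/2$ whose multiplicity is transcendental. He also reports a result of Das, Landsittel and Pham, who obtain transcendental multiplicities of primary ideals over uncountable algebraically closed fields of odd characteristic. In this section we see that over the prime field, in any characteristic, the multiplicities fill whole half-lines.

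\begin{theorem}
\label{cantor}
There is a constant $A$ such that for every admissible $\alpha$,
\[
\mu(g+f_\alpha)=A-\frac{12\,p^5(p-1)(p^2-1)}{(p^6-1)^2}\sum_{i\ge0}\alpha_i\,p^{-5i}.
\]
\end{theorem}

\begin{proof}
Theorem \ref{amp} with $k=1$ gives $\mu(g+f_\alpha)=(p^2-1)\sum_{n\ge1}p^{-7n}e_n(f_\alpha)$. Substitute Theorem \ref{hk}, and use $\sum_{n>i}(n-i)p^{-6n}=p^{6-6i}/(p^6-1)^2$.
\end{proof}

\begin{theorem}
\label{main1}
Every sufficiently large real number is $\mu(H)$ for some power series $H$ in $8$ variables over $F$.
\end{theorem}

\begin{proof}
The free digits contribute $\sum_{i\ge2}\alpha_{2i}p^{-10i}$ to the sum in Theorem \ref{cantor}. Multiply together $p^{10}-1$ series of the form $g+f_\alpha$, all in the same $8$ variables. The multiplicities add, and for each $i$ the digits $\alpha_{2i}$ can be made to add up to any integer from $0$ to $p^{10}-1$. So the multiplicities of these products fill an interval of positive length. Taking products again, we fill an interval of length $\ge1$. Finally, multiplication by $w^j$ adds $j$ to the multiplicity.
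\end{proof}

To reach small numbers we take the product before adding the Fermat form.

\begin{lemma}
\label{interval}
For each $k$, the set of numbers $\mu(G_k+f)$ contains an interval of positive length.
\end{lemma}

\begin{proof}
Put $\theta=p^{-2k-3}$ and fix an integer $K\ge2\theta^{-2}$. Let $f$ be a product of $K$ series of the form $f_\alpha$, in disjoint sets of variables. The rank of a tensor product of linear maps is the product of the ranks. So $1-\phi_f(1/q)$ is the product of the $K$ numbers $1-\phi_{f_\alpha}(1/q)$, each of which is at least $1-8/q$.

Fix $i_0\ge4$ with $(1-8p^{-i_0})^K\ge\frac12$, and set the free digits of index $<i_0$ equal to $0$ in every factor. List the remaining free digits of all the factors in order of increasing index. Then $\mu(G_k+f)$ becomes a function $\Psi$ of an infinite string of $0$'s and $1$'s. It is continuous, by Theorems \ref{amp} and \ref{hk}.

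Change a digit of index $i$ from $0$ to $1$. This leaves $\phi_{f_\alpha}(p^{-n})$ unchanged for $n\le i$, and lowers it by $12(p-1)(n-i)p^{i-5n-1}$ for $n>i$. So, whatever the other digits are, $\Psi$ drops by an amount between $\frac12C\theta^i$ and $C\theta^i$, where $C>0$ depends only on $p$ and $k$.

We finish as in Kakeya's argument for the subsums of a series. For a finite string $\sigma$, let $J_\sigma$ be the interval $[\Psi(\sigma111\cdots),\Psi(\sigma000\cdots)]$. If the digit following $\sigma$ has index $i$, then
\[
\Psi(\sigma011\cdots)\le\Psi(\sigma000\cdots)-\tfrac12KC\theta^{i+2}\le\Psi(\sigma000\cdots)-C\theta^i\le\Psi(\sigma100\cdots).
\]
Hence $J_{\sigma0}$ and $J_{\sigma1}$ cover $J_\sigma$. Given $\xi$ in $J_\emptyset$, we can therefore choose digits one at a time so that $\xi$ stays in $J_\sigma$. By continuity, $\Psi$ takes the value $\xi$ at the resulting infinite string.
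\end{proof}

\begin{theorem}
\label{main2}
Every real number $\xi\ge\min(p,4)$ is the Hilbert-Kunz multiplicity of a complete intersection $F[[u_1,\dots,u_r]]/I$. In particular, in characteristic $2$ every real number $\ge2$ is such a multiplicity.
\end{theorem}

\begin{proof}
Powers of a variable give the integers, so suppose $\xi>\min(p,4)$. There is an interval $[a,b]$, with $1\le a<b\le\xi$, consisting of multiplicities of complete intersections. When $\xi>p$ this follows from Lemma \ref{interval} and the bound in Theorem \ref{amp}, with $k$ large. When $\xi>4$ it follows from Lemma \ref{interval} with $k=2$ and Theorem \ref{ci}.

By Lemma \ref{near1} some quadric has multiplicity $\nu$ with $1<\nu\le b/a$. Then $\xi/\nu^j$ lies in $[a,b]$ for some $j\ge0$. Take the completed tensor product over $F$ of a complete intersection of multiplicity $\xi/\nu^j$ with $j$ copies of the quadric. Hilbert-Kunz functions multiply, so the product has multiplicity $\xi$.
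\end{proof}

\section{From matrices to polynomials}
\label{s4}

There are only countably many polynomials over $F$, so they need a different method. Brenner \cite{Br} passes from sheaf cohomology to modules of finite length, and then to rings, by adjoining variables and taking a subring. We follow that plan. But since we want to reach a prescribed number, we must arrange that every extra term picked up along the way is rational. We also want to end with a hypersurface.

\begin{definition}
$\cC$ is the set of real numbers $\xi$ such that $\xi-\mu(f)$ is rational for some polynomial $f\ne0$ over $F$ vanishing at the origin.
\end{definition}

Since $\mu(f_1f_2)=\mu(f_1)+\mu(f_2)$, the set $\cC$ is closed under addition. It contains $\Q$.

\begin{lemma}
\label{shift}
If $\xi\in\cC$, then for all large integers $N$ there is a polynomial $f$ over $F$ with $\mu(f)=\xi+N$.
\end{lemma}

\begin{proof}
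Say $\mu(f_0)-\xi=a/l$ with $a\in\Z$ and $l\ge1$. Counting monomials in $F[x^l,xy,y^l]$ gives $\mu(uv-w^l)=2-1/l$. Choose $j\ge0$ congruent to $a$ modulo $l$, and use the polynomials $f_0\,(uv-w^l)^jw^i$.
\end{proof}

Let $D$ be a finitely generated non-negatively graded domain over $F$, of dimension $d\ge1$, with $D_0$ a finite field. For a matrix $\Phi$ over $D$, $\Phi^{[q]}$ is the matrix of $q$th powers of the entries. For a module or sheaf $M$, $M^{(q)}$ is its pull-back by the $n$th power of the absolute Frobenius. Thus $(\coker\Phi)^{(q)}=\coker\Phi^{[q]}$. Given homogeneous parameters $t_1,\dots,t_d$ of $D$, put $\Lambda_q=D/(t_1^q,\dots,t_d^q)$. Let $\rho_q(\Phi)$ be the dimension of the image of $\Phi^{[q]}$, acting on column vectors over $\Lambda_q$.

\begin{lemma}
\label{transpose}
If $D$ has rank $s$ over $P=F[t_1,\dots,t_d]$, then $\dim\Lambda_q=sq^d+O(q^{d-1})$. Moreover $\rho_q(\Phi^T)=\rho_q(\Phi)+O(q^{d-1})$.
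\end{lemma}

\begin{proof}
A finitely generated torsion $P$-module has dimension $O(q^{d-1})$ modulo $(t_1^q,\dots,t_d^q)$. Choosing a free submodule $P^s\subset D$, we get $\dim\Lambda_q\le sq^d+O(q^{d-1})$.

Let $\eta:D\to P$ be a non-zero $P$-linear map. Define a symmetric form on $\Lambda_q$ by letting $\langle a,b\rangle$ be the coefficient of $(t_1\cdots t_d)^{q-1}$ in $\eta(ab)$. Since $D$ is a domain, the matrix of $\eta(ab)$ on $P^s$ has non-zero determinant. So our form has rank at least $sq^d-O(q^{d-1})$. This proves the first assertion, and shows that the radical of the form, which is an ideal, has dimension $O(q^{d-1})$. Over the quotient by the radical, a matrix and its transpose are adjoint maps, and so have equal rank.
\end{proof}

\begin{theorem}
\label{reduce}
Let $M$ be a finitely generated $D$-module killed by a power of the irrelevant ideal. Then $e(M)=\lim q^{-d}\dim M^{(q)}$ exists, and each positive rational multiple of $e(M)$ lies in $\cC$.
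\end{theorem}

\begin{proof}
Choose the $t_i$ to kill $M$, and let $\Phi$ be a presentation matrix with $b$ rows. Then $\dim M^{(q)}=b\dim\Lambda_q-\rho_q(\Phi)$. So it is enough to show, for any matrix $\Phi$, that $\rho=\lim q^{-d}\rho_q(\Phi)$ exists and that $-2\rho/l\in\cC$ for every $l\ge1$.

Let $(a_{ij})$ be the symmetric matrix
$\left(\begin{smallmatrix}0&\Phi\\ \Phi^T&0\end{smallmatrix}\right)\oplus\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and let $m\ge4$ be its size. In $D[y_1,\dots,y_m]$ put
\[
\theta=\sum_{i<j}a_{ij}\prod_{k\ne i,j}y_k .
\]
We compute the dimension of the quotient of $D[y_1,\dots,y_m]$ by the $t_i^q$, the $y_i^{2q}$ and $\theta^q$. With $Y_i=y_i^q$, it is $q^m$ times the dimension of the cokernel of $\theta^q$ on $\Lambda_q[Y_1,\dots,Y_m]/(Y_1^2,\dots,Y_m^2)$. Grade this ring by degree in the $Y_i$. Then $\theta^q$ kills everything of degree $>2$. On degree $0$ it acts by a column and on degree $2$ by a row. Each of these has $1$ as an entry, and so has rank $\dim\Lambda_q$. On degree $1$ it acts by the matrix $(a_{ij}^q)$. So the dimension we want is
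\[
q^m\big((2^m-4)\dim\Lambda_q-\rho_q(\Phi)-\rho_q(\Phi^T)\big).
\]

Let $h$ be the minimal polynomial of $\theta$ over the polynomial ring $P'=F[t_1,\dots,t_d,y_1^2,\dots,y_m^2]$. It is a polynomial over $F$ in $d+m+1$ variables, and it vanishes at the origin because $\theta$ is in the irrelevant ideal. The ring $D[y_1,\dots,y_m]$ is a finite module, of some rank $\nu$, over the hypersurface ring $P'[\theta]$. So the dimension above, divided by $q^{d+m}$, tends to $\nu\mu(h)=\mu(h^\nu)$. By Lemma \ref{transpose}, $\rho$ exists and $\mu(h^\nu)=(2^m-4)s-2\rho$. Thus $-2\rho\in\cC$.

Finally replace $D$ by $D[x^l,xy,y^l]$, adjoin $x^l$ and $y^l$ to the parameters, and replace $\Phi$ by $(xy)^{l-1}\Phi$. This multiplies $\rho_q$ by the number of pairs $0\le i,j<q$ with $i\equiv j$ modulo $l$. So it replaces $\rho$ by $\rho/l$.
\end{proof}

A graded matrix contributes to $e(M)$ in all degrees at once, and there are usually degrees in which its rank is unknown. The next theorem lets us keep only the degrees we want.

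\begin{theorem}
\label{window}
Let $X$ be an integral projective scheme of dimension $m\ge1$ over a finite field $k$. Let $\cO(1)$ be an ample line bundle with $m+1$ sections that have no common zero. Let $\Phi:\bigoplus_\kappa\cO(b_\kappa)\to\bigoplus_\lambda\cO(b'_\lambda)$ be a map, with all $b_\kappa,b'_\lambda\ge2m+2$. Let $r_q(\nu)$ be the rank of the map induced by $\Phi^{[q]}$ from $\bigoplus H^0(\cO(qb_\kappa+\nu))$ to $\bigoplus H^0(\cO(qb'_\lambda+\nu))$. Then
\[
r=\lim q^{-m-2}\sum_{0\le i,j<q}r_q(i+j)
\]
exists, and each positive rational multiple of $-r$ lies in $\cC$.
\end{theorem}

\begin{proof}
The ring $R=\bigoplus_{\nu\ge0} H^0(\cO(\nu))$ is finite over the polynomial ring $P$ generated over $k$ by the $m+1$ sections. Put
\[
D=\bigoplus_{i,j\ge0}R_{i+j}\,u^iv^j,\qquad D'=\bigoplus_{i,j\ge0}P_{i+j}\,u^iv^j .
\]
Then $D$ is a graded domain of dimension $m+2$, finite over the toric ring $D'$. Let $\fu_a$ and $\fv_a$ be the ideals of $D$ generated by $P_au^a$ and $P_av^a$. The ideal $\fu_a+\fv_b$ is extended from a monomial ideal of $D'$ of finite colength. So $e(D/(\fu_a+\fv_b))$ is an integer times the volume of a finite union of rational polytopes, and is rational.

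Put $l=m+1$. Any monomial of degree $\ge(a+m)q$ in $P$ is divisible by the $q$th power of a monomial of degree $a$. Take $q$ larger than the degrees of a set of generators of the $P$-module $R$. Then:
\begin{itemize}
\item[$(*)$] The part of $\fu_a^{[q]}$ of bidegree $(i,j)$ is $0$ if $i<aq$. It is all of $R_{i+j}u^iv^j$ if $i\ge aq$ and $i+j\ge(a+l)q$.
\end{itemize}
The same holds for $\fv_a$, with $i$ and $j$ interchanged.

Put $a_\kappa=b_\kappa-l$ and $a'_\lambda=b'_\lambda-l$; these are $\ge l$. Take $K$ greater than all the $b_\kappa$ and $b'_\lambda$, and set
\[
M_1=\bigoplus_\kappa\Big(D/(\fu_{a_\kappa}+\fv_K)\oplus D/(\fu_K+\fv_l)\Big),\qquad M_2=\bigoplus_\lambda D/(\fu_{a'_\lambda+1}+\fv_{l+1}).
\]
Let $\beta_1:\bigoplus_\kappa D\to M_1$ be the diagonal map. Its cokernel is $M_0=\bigoplus_\kappa D/(\fu_{a_\kappa}+\fv_l)$. Let $\beta_2:\bigoplus_\kappa D\to M_2$ have entries $\Phi_{\lambda\kappa}u^{b'_\lambda-b_\kappa}$; note that $\Phi_{\lambda\kappa}=0$ when the exponent is negative. Let $M$ be the cokernel of $(\beta_1,\beta_2)$. Since pull-back is right exact,
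\[
\dim M^{(q)}=\dim M_0^{(q)}+\dim M_2^{(q)}-\dim\beta_2^{[q]}\big(\ker\beta_1^{[q]}\big).
\]

We evaluate the last term. By $(*)$, $\beta_2^{[q]}$ kills everything of bidegree $(i,j)$ with $i\ge Kq$ or $j\ge Kq$. In the other bidegrees, the $\kappa$th summand of $\ker\beta_1^{[q]}$ is $\fu_{a_\kappa}^{[q]}\cap\fv_l^{[q]}$. By $(*)$ this is everything in the bidegrees $(a_\kappa q+i,\,lq+j)$ with $i,j\ge0$, and is $0$ elsewhere. For fixed $i,j\ge0$, $\beta_2^{[q]}$ carries these parts, by the matrix $\Phi^{[q]}$, to the parts of $M_2^{(q)}$ of bidegrees $(a'_\lambda q+i,\,lq+j)$. Using $(*)$ once more, the latter parts are $R_{qb'_\lambda+i+j}$ if $i$ and $j$ are both $<q$, and are $0$ otherwise.

So the last term is $\sum_{0\le i,j<q}r_q(i+j)$. Since $e(M_0)$ and $e(M_2)$ are rational, Theorem \ref{reduce} completes the proof.
\end{proof}

\section{Algebraic numbers and periods}
\label{s5}

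We apply Theorem \ref{window} to a projective bundle over a power of an elliptic curve. Such varieties were used by Cutkosky \cite{Cu} to produce irrational volumes of divisors, and later in \cite{KLM} and \cite{BN} to produce transcendental volumes and further algebraic ones.

\begin{theorem}
\label{det}
Let $S_*,S_0,\dots,S_k$ be symmetric $r$ by $r$ matrices over $\Q$, with $k\ge1$. Suppose that $S_*$ and $S_*+S_1,\dots,S_*+S_k$ are positive definite. Then $\cC$ contains each positive rational multiple of
\[
J=\int_0^2\int_{[0,1]^k}\min(s,2-s)\,\Big|\det\Big(S_0+sS_*+\sum_{j=1}^k t_jS_j\Big)\Big|\,dt\,ds .
\]
\end{theorem}

\begin{proof}
After scaling we may assume that all entries are even integers. Let $E$ be an elliptic curve over $F$ and let $A=E^r$, with its product principal polarization. A vector $v\in\Z^r$ gives a map $A\to E$, and the pull-back of the origin is a divisor whose associated endomorphism of $A$ is $vv^T$. Matrices of this form include a basis of the symmetric integer matrices. So we get an additive map $S\mapsto L(S)$ from such matrices to $\mathrm{Pic}\,A$, with $L(S)$ corresponding to the endomorphism $S$.

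We need three facts from \cite[\S\S6, 16, 21]{Mu}. If $S$ is positive definite then $L(S)$ is ample. The square of an ample bundle is globally generated. If $\det S\ne0$ then $L(S)$ has just one non-zero cohomology group, and its dimension is $|\det S|$.

Let $X=\mathrm{Proj}\,\mathrm{Sym}\big(L(S_*)\oplus\bigoplus_{j=1}^kL(S_*+S_j)\big)$. It is smooth of dimension $m=r+k$, and $\cO(1)$ is ample and globally generated. After a finite extension of the ground field, $\cO(1)$ has $m+1$ sections with no common zero. The extension multiplies all dimensions by a fixed integer, which we may ignore.

$X$ contains $\mathrm{Spec}\,\mathrm{Sym}\big(\bigoplus_{j=1}^kL(S_j)\big)$ as an open set, and there $\cO(1)$ is the pull-back of $L(S_*)$. Let $\cF$ be the sheaf $L(S_0)$, placed on the zero section of this open set. The direct image of $\cF^{(q)}(\nu)$ on $A$ is
\[
\bigoplus_{0\le a_1,\dots,a_k<q}L\Big(qS_0+\nu S_*+\sum a_jS_j\Big).
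\]
Let $h_q(\nu)$ be the total dimension of the cohomology of $\cF^{(q)}(\nu)$. For fixed $a_1,\dots,a_k$ the determinant of the matrix above vanishes for at most $r$ values of $\nu$. And for $0\le\nu<2q$ each summand has cohomology of dimension $O(q^r)$, by the usual bound for products of powers of fixed line bundles. So the summands with determinant $0$ are negligible, and a Riemann sum gives
\[
\lim q^{-m-2}\sum_{0\le i,j<q}h_q(i+j)=J .
\]

Choose $b_0\ge2m+2$ so that $\cO(b)$ has no higher cohomology for $b\ge b_0$. Resolve $\mathcal{E}xt^k(\cF,\cO_X)$ by finite sums of bundles $\cO(-b)$ with $b\ge b_0$, and dualize. Since $\cF$ is a line bundle on a smooth subvariety of codimension $k$, we get a complex $C^0\to C^1\to\cdots$ whose only cohomology sheaf is $\cF$, in degree $k$. Frobenius is flat on $X$. So for $\nu\ge0$, the cohomology of $\cF^{(q)}(\nu)$ is that of the complex $H^0\big((C^\bullet)^{(q)}(\nu)\big)$, and it occurs in degrees $k,\dots,k+r$ of this complex.

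Each of these $r+1$ groups has dimension equal to the dimension of a term minus the ranks of the two adjacent differentials. The dimensions of the terms are given by the Hilbert polynomial of $X$, and contribute a rational number to $J$. Each rank occurs with a minus sign, and Theorem \ref{window} applies to it.
\end{proof}

The matrices $S_j$ need not be definite, and this lets us bring in arbitrary polynomials. Symmetric determinantal representations of all real polynomials were found in \cite{HMV}. We need only a simple version.

\begin{lemma}
\label{pencil}
For $P\in\Q[t_1,\dots,t_k]$ there is a symmetric matrix $S(t)$, with entries of degree $\le1$ over $\Q$, such that $\det S(t)=\pm2P(t)$ and $S(t)$ has corank $\le1$ at every point.
\end{lemma}

\begin{proof}
List the monomials of degree $\le\deg P$, by increasing degree, in a column $v$. Each entry after the first is some $t_j$ times an earlier one. So $Uv=e$, where $e=(1,0,\dots,0)^T$ and $U$ is unipotent triangular with entries of degree $\le1$. Write $P=c^Tv=c^TU^{-1}e$ with $c$ rational, and take
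\[
S=\begin{pmatrix}0&U&e\\U^T&0&c\\e^T&c^T&0\end{pmatrix}.
\]
Deleting the last row and column leaves a matrix of determinant $\pm1$, and its Schur complement is $-2P$.
\end{proof}

By a \emph{box} we mean a product of closed intervals with rational endpoints.

\begin{lemma}
\label{cube}
Let $P,B\in\Q[t_1,\dots,t_k]$ and $t^0\in\R^k$, with $P(t^0)=0$ and $B(t^0)>0$. Then for each box $\Pi$ in a sufficiently small neighborhood of $t^0$, the integral $\int_{\Pi\cap\{P<0\}}B\,|P|^3\,dt$ lies in $\cC$.
\end{lemma}

\begin{proof}
Take $S$ as in Lemma \ref{pencil}. Put $\Delta(s,t)=\pm\frac12\det(S(t)+sI)$, with the sign that makes $\Delta(0,t)=P(t)$. Since $0$ is a simple eigenvalue of $S(t^0)$, the partial derivative $\Delta_s(0,t^0)$ is not $0$. Replacing $S$ by $-S$ if necessary, we may assume it is positive.

Let $G=B\Delta^3$. Then $G_{ss}=W\Delta$, where $W=B(6\Delta_s^2+3\Delta\Delta_{ss})$ is positive at $(0,t^0)$. Choose a rational $\varepsilon>0$ and a neighborhood $\Omega$ of $t^0$ so that $\Delta_s$ and $W$ are positive on $[0,2\varepsilon]\times\Omega$, and $\Delta(\varepsilon,t)>0$ on $\Omega$. For $t\in\Omega$ consider
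\[
I(t)=\int_0^{2\varepsilon}\min(s,2\varepsilon-s)\,W\,(|\Delta|-\Delta)\,ds .
\]
If $P(t)\ge0$ then $I(t)=0$. If $P(t)<0$, then $\Delta$ changes sign just once, at some $\sigma$ in $(0,\varepsilon)$. Both $G$ and $G_s$ vanish there, so
\[
I(t)=-2\int_0^\sigma s\,G_{ss}\,ds=-2G(0,t)=2B|P|^3 .
\]
The term $-\Delta$ contributes a rational number to $\int_\Pi I(t)\,dt$. So it is enough to show that $\cC$ contains the positive rational multiples of the integral of $\min(s,2\varepsilon-s)\,W|\Delta|$ over $[0,2\varepsilon]\times\Pi$.

Rescale $s$, and translate and rescale the $t_j$, so that this domain becomes $[0,2]\times[0,1]^k$. If $\Pi$ lies close enough to $t^0$, two things hold in the new coordinates. First, the matrix $S(t)+\varepsilon sI$ satisfies the hypothesis of Theorem \ref{det}. Second, $W>0$ on $[0,2]\times[-2,3]^k$.

Put $x_j=s+t_j$. As a polynomial in $s,x_1,\dots,x_k$, $W$ is positive on $[0,2]\times[0,3]^k$. By Bernstein's theorem, a polynomial that is positive on a box has positive coefficients in the Bernstein basis of any large enough degree. So $W$ is a positive rational combination of products of the forms $s$, $2-s$, $x_j$ and $3-x_j$. Given such a product, enlarge our matrix by one diagonal entry $s$, $s-2$, $s+t_j$ or $s+t_j-3$ for each factor. This multiplies the absolute value of the determinant by the given product, and preserves the hypothesis of Theorem \ref{det}. That theorem completes the proof.
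\end{proof}

Call a function or germ on $\R^k$ a \emph{Nash} function if it is real analytic and algebraic over $\Q(t_1,\dots,t_k)$. We allow $k=0$, where a Nash function is a real algebraic number. Write $\partial_i$ for $\partial/\partial t_i$.

\begin{lemma}
\label{nash}
Let $\varphi$ be a Nash germ at $t^0\in\R^k$. Then there are Nash germs $\zeta,\psi_1,\dots,\psi_k$ and polynomials $P,H\in\Q[t,z]$ such that
\begin{enumerate}
\item[(1)] $P(t,\zeta)=0$ and $P_z(t^0,\zeta(t^0))>0$;
\item[(2)] $P^3$ divides $H_z$;
\item[(3)] $\varphi=H(t,\zeta)+\sum\partial_i\psi_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are four steps.

I) We use the argument of Artin and Mazur \cite{AM}. Let $\cN_0$ be the integral closure of $\Q[t]$ in $\Q(t,\varphi)$. Its elements are meromorphic germs that are integral over the analytic germs, so they are analytic. They define a local analytic section of $\mathrm{Spec}(\cN_0\otimes\C)\to\C^k$ near $t^0$. This variety is normal, hence analytically irreducible at each point. So it coincides locally with the section, and the map is \'etale at the point of the section over $t^0$. Also $\varphi$, being rational and holomorphic there, is regular there. Thus there is $a\in\cN_0$ with $a(t^0)\ne0$ such that $\cN=\cN_0[1/a]$ is \'etale over $\Q[t]$ and contains $\varphi$. The ring $\cN$ is a domain of Nash germs, and is stable under the $\partial_i$.

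II) The complex fiber of $\mathrm{Spec}\,\cN$ over $t^0$ is finite and reduced. Some $y\in\cN_0$ separates its points. After multiplying $y$ by a large integer, $\zeta=y+1/a$ separates them too. Write $\Q[t,\zeta]=\Q[t,z]/(P)$. Since $\cN=\cN_0[\zeta]$, the ring $\cN$ is finite over $\Q[t,\zeta]$. Its fiber over the complex point $(t^0,\zeta(t^0))$ is a single reduced point. By Nakayama's lemma, the two rings agree near this point after extending scalars to $\C$. It follows that $P_z\ne0$ there, and a change of sign gives (1). It also follows that $\cN/\Q[t,\zeta]$ is a torsion module. So there is $h\ne0$ in $\cN$ with $h\cN\subset P_z(t,\zeta)^8\,\Q[t,\zeta]$.

III) We claim that $\cN=h\cN+\sum\partial_i\cN$. Let $\lambda$ be a $\Q$-linear functional vanishing on the right hand side, and let $\mathfrak{a}$ be the ideal of all $b$ with $\lambda(b\cN)=0$. It contains $h$, and the Leibniz rule shows that it is stable under the $\partial_i$. If $\mathfrak a$ lay in a maximal ideal, all the derivatives of $h$ would vanish at a point of $\mathrm{Spec}\,\cN$. As $\cN$ is a domain, \'etale over $\Q[t]$, this would force $h=0$. So $1\in\mathfrak a$ and $\lambda=0$.

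IV) We now have $\varphi=\gamma(t,\zeta)+\sum\partial_i\psi_i$, where $\gamma\in\Q[t,z]$ is divisible by $P_z^8$. Let $\nabla=P_z^{-1}\partial/\partial z$. If $j\ge2$, $\nabla$ takes multiples of $P_z^j$ to multiples of $P_z^{j-2}$. So $\nabla^i\gamma$ is a polynomial for $i\le4$. Put $H=\sum_{i=0}^3(-P)^i\nabla^i\gamma/i!$. Then $H\equiv\gamma$ modulo $P$, and $H_z=-P^3P_z\nabla^4\gamma/6$. This gives (2) and (3).
\end{proof}

\begin{theorem}
\label{main3}
Let $\xi$ be a real algebraic number. More generally, let $\xi$ be the integral over a box of a function that is Nash on a neighborhood of the box. Then for every prime $p$ and all sufficiently large integers $N$, there is a polynomial over $\Z/p$ whose Hilbert-Kunz multiplicity is $\xi+N$.
\end{theorem}

\begin{proof}
By Lemma \ref{shift} it suffices to show that $\int_\Pi\varphi\,dt\in\cC$ for each box $\Pi\subset\R^k$ and each $\varphi$ that is Nash near $\Pi$. We use induction on $k$. The argument includes the case $k=0$, which is that of algebraic numbers.

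Since $\Pi$ is compact and $\cC$ is closed under addition, we may subdivide $\Pi$. So we need only treat boxes that lie in a small neighborhood of a given point $t^0$. Apply Lemma \ref{nash} at $t^0$. The integral of $\partial_i\psi_i$ is a sum of integrals of the Nash functions $\psi_i$ and $-\psi_i$ over two faces of $\Pi$, so it lies in $\cC$ by induction. (When $k=0$ there are no such terms.) It remains to treat $H(t,\zeta)$.

Put $B=-H_z/P^3$. Subtracting $jP^4$ from $H$ leaves $H(t,\zeta)$ unchanged and adds $4jP_z$ to $B$. So we may assume that $B>0$ at $(t^0,\zeta(t^0))$. Choose rationals $z_0<\zeta(t^0)<z_1$ close to $\zeta(t^0)$. If $\Pi$ is close enough to $t^0$, then Lemma \ref{cube} applies to $\Pi\times[z_0,z_1]$, the graph of $\zeta$ lies between $z_0$ and $z_1$, and $P<0$ exactly below the graph. So $\cC$ contains
\[
\int_\Pi\int_{z_0}^{\zeta(t)}H_z\,dz\,dt=\int_\Pi H(t,\zeta(t))\,dt-\int_\Pi H(t,z_0)\,dt .
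\]
The last integral is rational, and we are done.
\end{proof}

\begin{remark}
Ayoub \cite{Ay} shows that every period in the sense of Kontsevich and Zagier is the integral over a unit cube of a function that is holomorphic near the closed unit polydisc and algebraic over $\Q(t_1,\dots,t_k)$. The real part of such a function is Nash near the cube. So Theorem \ref{main3} applies to all real periods.
\end{remark}

\section{Some examples, and a question left open}
\label{s6}

Take $p=2$, the setting of \cite{M09a}. Theorem \ref{cantor} then reads
\[
\mu(x^3+y^3+f_\alpha)=A-\frac{128}{441}\sum_i\frac{\alpha_i}{32^{\,i}} .
\]
Distinct admissible $\alpha$ give distinct multiplicities, so all but countably many of these $7$-dimensional hypersurfaces have transcendental multiplicity. The same is true for every $p$.

For polynomials, Theorem \ref{main3} shows that in each characteristic every real number field is generated by a single Hilbert-Kunz multiplicity. In particular every degree occurs, including the degree $8$ sought in the last section of \cite{M09a}. (We have not determined the degree of the particular example considered there.) The integrals $\int_0^14\,dt/(1+t^2)$ and $\int_0^1dt/(1+t)$ show that $\pi+N$ and $\log2+N$ are also multiplicities of polynomials for large $N$. Our polynomials are in general reducible, and our lower bound for $N$ depends on $\xi$ and $p$.

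The natural complete statement would be that every real number $\ge1$ is a Hilbert-Kunz multiplicity in every characteristic. Theorem \ref{main2} proves this outside the interval from $1$ to $\min(p,4)$. Its proof shows that the complete statement would follow if one could find intervals of multiplicities arbitrarily close to $1$. Adding a quadratic form to $f_\alpha$ does give multiplicities near $1$. But these depend on all the values $\phi_{f_\alpha}(i/q)$, while Theorem \ref{hk} controls only $\phi_{f_\alpha}(1/q)$, and we have not been able to close this gap.

\end{document}
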